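\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}

\begin{document}
\title[Doubling CAT(0) spaces]{Doubling CAT(0) spaces without bi-Lipschitz embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact doubling $\CAT(0)$ space that has no bi-Lipschitz embedding in Hilbert space, or in any uniformly convex Banach space. Thus the embedding theorem of Lang and Plaut for spaces of nonpositive curvature is false without its hypothesis that geodesics can be extended, and the theorem of Gupta, Krauthgamer and Lee on doubling trees has no analogue in dimension two. Our space has Assouad dimension $2$, which is the least possible value. We give similar examples among $\CAT(-1)$ spaces, among $\CAT(0)$ square complexes, and among topological balls in $\R^3$ with their intrinsic metric. The proof converts a bi-Lipschitz embedding of the space into an online embedding of a doubling tree.
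\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A metric space that embeds in some Euclidean space under a bi-Lipschitz map must be doubling. The bi-Lipschitz embedding problem asks what has to be added to this condition to make it sufficient. Lang and Plaut \cite{LP} proposed adding embeddability in Hilbert space, and this was recently shown to be insufficient \cite{OAI}. The most successful answers so far are curvature conditions. Eriksson-Bique \cite{EB} obtained uniform embeddings of balls in manifolds with a two-sided bound on sectional curvature. Romney \cite[Thm.~1.2]{Rom} combined this with a criterion of Seo \cite{Seo} to allow the curvature to blow up along a singular set, as it does in the Grushin plane. Zolotov \cite{Zol} then showed that a lower bound is enough. In particular, an Alexandrov space of nonnegative curvature is embeddable as soon as it is doubling.

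This paper concerns the other one-sided condition. Is every doubling $\CAT(0)$ space embeddable in Euclidean space? The answer is yes in two quite different cases. Lang and Plaut \cite{LP} proved it when every geodesic segment extends to a ray, which covers Hadamard manifolds. Gupta, Krauthgamer and Lee \cite{GKL} proved it for trees, where no extension property is needed; see also Lee, Naor and Peres \cite{LNP}. We are not aware of an earlier answer in the general case. Our main result is that the answer is no, even if the target is allowed to be infinite-dimensional.

\begin{thm}\label{thm:main}
There is a compact $\CAT(0)$ space $\bX$ of Assouad dimension $2$ that admits no bi-Lipschitz embedding in any uniformly convex Banach space. In particular, $\bX$ is doubling and does not embed in Hilbert space or in any Euclidean space. Moreover, $\bX$ is bi-Lipschitz equivalent to a $\CAT(-1)$ space.
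\end{thm}

The dimension cannot be lowered. A complete $\CAT(0)$ space of Assouad dimension less than $2$ has topological dimension at most $1$. It is therefore a tree \cite{Kle}, and it is embeddable by \cite{GKL}. Theorem \ref{thm:main} also shows that in Romney's theorem the assumption of bounded curvature cannot be weakened to an upper bound, even when the bound is $0$ and the singular set is a point.

The example can be realized in two classical settings. The first of these shows that the class of targets in Theorem \ref{thm:main} is the natural one. The second shows that the theorem of Lang and Plaut already fails for flat three-dimensional manifolds with boundary.

\begin{thm}\label{thm:square}
There is a locally finite, doubling $\CAT(0)$ square complex $\bY$ that embeds quasi-isometrically in a Banach space $E$ if and only if $E$ is not superreflexive.
\end{thm}

\begin{thm}\label{thm:solid}
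There is a set $K\subset\R^3$, homeomorphic to a closed three-dimensional ball, whose intrinsic metric is doubling and $\CAT(0)$ but admits no bi-Lipschitz embedding in any uniformly convex Banach space.
\end{thm}

None of the three standard obstructions to embedding is present in $\bX$. Large binary trees \cite{Bou} are ruled out by the doubling property. Laakso graphs \cite{Laa,LP} are ruled out by the quadrilateral inequality in $\CAT(0)$ spaces. The Heisenberg group does not embed in $L^1$ \cite{CK}, whereas $\bX$ is bi-Lipschitz to a subset of the product of a line and a tree, and so embeds in $L^1$.

Our obstruction is as follows. The known embeddings of a doubling tree use advance knowledge of which branches are the long ones. Suppose instead that the tree is revealed one vertex at a time, and that each vertex has to be placed at once and for good. We show that the distortion of such an \emph{online} embedding is unbounded. We then build a complex of rectangles in which every vertex is replaced by a long horizontal segment. Above this segment, all the possible continuations of the tree are placed side by side. Only one continuation is visible at any given location, so the complex is doubling. After iterating the construction, we can find in any embedding a region where the long segments have almost parallel images. The position of each vertex there has been fixed independently of the continuation, and the result is an online embedding.

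Several ingredients are borrowed. The estimate for a fork, and its iteration over scales, come from Kloeckner's proof \cite{Klo} of Bourgain's theorem. Online embeddings were introduced by Indyk, Magen, Sidiropoulos and Zouzias \cite{IMSZ}; see also Newman and Rabinovich \cite{NR}. Encoding an online game by nested intervals is a method from graph coloring, developed by Krawczyk and Walczak \cite{KW} from a construction of Burling. Chepoi and Hagen \cite{CH} used Burling's construction to find $\CAT(0)$ cube complexes with no isometric embedding in a finite product of trees. Forcing the stretch of a map to increase at every level is Laakso's argument \cite{Laa}. The idea that an almost extremal stretch freezes the displacement between parallel sheets is, to our knowledge, due to \cite{OAI}; we use no result of that paper.

Section \ref{sec:background} collects definitions and the theorems that we quote. The spaces $\bX$ and $\bY$ are defined in Section \ref{sec:definition}, and their curvature and dimension are determined in Section \ref{sec:geometry}. Theorem \ref{thm:main} is proved in Section \ref{sec:nonembedding}, and Theorems \ref{thm:square} and \ref{thm:solid} in Section \ref{sec:models}.

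\section{Background}\label{sec:background}

\subsection{Bi-Lipschitz maps}

All Banach spaces are real and nonzero. After multiplication by a scalar, a bi-Lipschitz embedding $F$ of $(X,d)$ in a Banach space $E$ satisfies
\[
D^{-1}d(p,p')\le\|F(p)-F(p')\|\le d(p,p')
\]
for some $D\ge1$ and all $p,p'\in X$. We then say that it has \emph{distortion} at most $D$. A \emph{quasi-isometric embedding} satisfies the same inequalities up to a multiplicative and an additive constant.

For $A\subset X$, let $\mathcal N(A,r)$ be the least number of sets of diameter at most $r$ that cover $A$. The space $X$ is \emph{$(C,s)$-homogeneous} if $\mathcal N(A,r)\le C(R/r)^s$ whenever $\diam A\le R$ and $0<r\le R$. The infimum of the possible $s$ is the \emph{Assouad dimension} of $X$. It is a bi-Lipschitz invariant, and it is finite exactly when $X$ is doubling.

For $0<\epsilon\le1$, the \emph{modulus of convexity} of $E$ is
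\[
\delta_E(\epsilon)=\inf\{1-\tfrac12\|a+b\| : \|a\|\le1,\ \|b\|\le1,\ \|a-b\|\ge\epsilon\}.
\]
Taking $b=0$ shows that $\delta_E(\epsilon)\le1/2$. The space $E$ is \emph{uniformly convex} if $\delta_E(\epsilon)>0$ for every $\epsilon$. By Enflo's theorem \cite{Enf}, $E$ is \emph{superreflexive} if and only if it has an equivalent uniformly convex norm. The next two results are needed only for Theorem \ref{thm:square}.

\begin{thm}[Bourgain \cite{Bou}]\label{thm:bourgain}
If $E$ is not superreflexive, then the finite complete binary trees embed in $E$ with uniformly bounded distortion.
\end{thm}

\begin{thm}[Ostrovskii \cite{Ost}]\label{thm:ostrovskii}
Let $V$ be a metric space in which every ball is a finite set. If the finite subsets of $V$ embed in a Banach space $E$ with uniformly bounded distortion, then $V$ admits a bi-Lipschitz embedding in $E$.
\end{thm}

\subsection{Upper curvature bounds}

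Let $\kappa\le0$. A geodesic space is $\CAT(\kappa)$ if its triangles are at least as thin as their comparison triangles in the plane of constant curvature $\kappa$. We refer to Bridson and Haefliger \cite{BH} for the theory. We use the following theorem \cite[Thm.~II.11.1]{BH}.

\begin{thm}[Reshetnyak]\label{thm:gluing}
If two $\CAT(\kappa)$ spaces are glued along an isometry between complete convex subsets, then the result is $\CAT(\kappa)$ and contains both spaces isometrically.
\end{thm}

Note also that an increasing union of $\CAT(\kappa)$ spaces, each contained isometrically in the next, is $\CAT(\kappa)$.

\section{Definition of the spaces}\label{sec:definition}

\subsection{Stacks}

Let $\T$ be a metric tree with countably many edges, each of finite length, and with a root $o$ that has exactly one child. For a vertex $v\ne o$, let $e_v$ be the closed edge joining $v$ to its parent.

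\begin{defi}\label{defi:stack}
Suppose that each vertex $v\ne o$ is assigned a nonempty closed convex set $Q_v\subset\R^q$, its \emph{footprint}, and that $Q_v\subset Q_w$ whenever $v$ is a child of a vertex $w\neq o$. The associated \emph{stack} is
\[
X=\bigcup_{v\ne o}Q_v\times e_v\subset\R^q\times\T .
\]
Its \emph{base} is the footprint of the child of $o$, and its \emph{height} is $\sup_{p\in\T}d_\T(o,p)$. We write $d$ for the length metric that $X$ inherits from the $\ell^2$-product $\R^q\times\T$, and we set
\[
d_1\big((x,p),(x',p')\big)=|x-x'|+d_\T(p,p').
\]
\end{defi}

Except in the proof of Theorem \ref{thm:solid}, we have $q=1$. A stack is then a union of Euclidean rectangles, each standing on the top side of its parent. A stack may be rescaled, and it may be translated in $\R^q$. If the base of a stack $X'$ is contained in a footprint $Q_v$ of $X$, we may \emph{attach} $X'$ to $X$ at $v$ by identifying its root with $v$. The result is again a stack.

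\subsection{Trees and histories}

We define finite trees $T_0,T_1,\dots$ with edges of length $1$. Each has two marked leaves, its \emph{root} and its \emph{tip}. The tree $T_0$ is a single edge. For $j\ge1$, the tree $T_j$ consists of $j+2$ copies $A_1,\dots,A_j,B,B'$ of $T_{j-1}$. The tip of $A_i$ is identified with the root of $A_{i+1}$ for $i<j$, and the tip of $A_j$ is identified with the roots of both $B$ and $B'$. The root of $T_j$ is that of $A_1$, and its tip is that of $B$. Using the tip of $B'$ instead would give an isomorphic marked tree.

The \emph{spine} of $T_j$ is the geodesic from its root to its tip. By induction, $T_j$ has $(j+2)!/2$ edges, its spine has length
\[
h_j=(j+1)!,
\]
every point lies within distance $h_j$ of the root, and every vertex has at most two children.

Fix $k\ge1$, and let $m$ be the number of edges of $T_k$.

\begin{defi}\label{defi:history}
A \emph{history} of length $i\ge0$ is a sequence $\sigma=(a_1,\dots,a_i)$ of integers with $0\le a_j<j$. It determines a tree $T(\sigma)$ with vertices $0,\dots,i$ and root $0$, in which $j$ is a child of $a_j$. We write $d_\sigma$ for the graph metric of $T(\sigma)$, and $\sigma|j$ for $(a_1,\dots,a_j)$. A history is \emph{complete} if $T(\sigma)$ is isomorphic to $T_k$ as a rooted tree. It is \emph{admissible} if it is an initial segment of a complete history.
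\end{defi}

An admissible history of length less than $m$ has at least one and at most $m$ admissible extensions by one term.

\subsection{The building block}\label{sec:block}

Fix also positive integers $\bN=(N_0,\dots,N_{m-1})$. Put
\[
H=h_k+1,\qquad \ell=\ell_m=16H,\qquad \ell_i=N_i\,m\,\ell_{i+1}\quad(0\le i<m),\qquad L=\ell_0 .
\]
Thus $L$ is a multiple of $\ell$, and $L>\ell$.

We define labelled closed intervals of generations $0,\dots,m$. An interval of generation $i$ has length $\ell_i$, and its label is an admissible history of length $i$. The only interval of generation $0$ is $[0,L]$, and its label is the empty history. Let $J$ be an interval of generation $i<m$ with label $\sigma$. Divide $J$ into $N_i$ equal \emph{windows}, and divide each window into $m$ equal intervals of generation $i+1$. Label these intervals by admissible extensions of $\sigma$, in such a way that \emph{every admissible extension of $\sigma$ by one term occurs in every window}.

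The stack $G=G(k,\bN)$ has a root $o$ and one further vertex $v_J$ for each labelled interval $J$. The footprint of $v_J$ is $J$, and all edges have length $1$. The vertex $v_{[0,L]}$ is the child of $o$. If $J$ has label $(a_1,\dots,a_i)$ with $i\ge1$, then the parent of $v_J$ is $v_{J'}$, where $J'$ is the interval of generation $a_i$ that contains $J$.

Let $J_0\supset\dots\supset J_m$ be intervals of generations $0,\dots,m$, and let $\sigma$ be the label of $J_m$. Then $i\mapsto v_{J_i}$ is an isometric embedding of $T(\sigma)\cong T_k$. Hence the edges whose footprint contains $J_m$ form a copy of the tree $\widehat T_k$ obtained from $T_k$ by adding one edge below the root. In particular, $G$ has height $H$.

\subsection{Iteration}\label{sec:iteration}

Set $r_n=L^{-n}$. We start from $G$, and we say that its edges and its non-root vertices have \emph{level} $0$. Suppose that level $n$ has been constructed. A \emph{tile of level $n$} is a segment $[x,x+r_n]\times\{v\}$, where $v$ has level $n$, $x\in r_n\Z$, and $[x,x+r_n]\subset Q_v$. For each such tile, attach at $v$ a copy of $G$, rescaled by $r_{n+1}$, whose base is $[x,x+r_n]$. The new edges and vertices have level $n+1$.

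We stop after level $L$, and we call the resulting finite stack $X(k,\bN)$. Its base is $[0,L]$, and its height is at most $2H\le L$. Its \emph{nodes} are the points $(x,v)$ for which $v$ is a vertex and $x\in r_L\Z$.

Let $X_1,X_2,\dots$ be a list of the stacks $X(k,\bN)$ in which each one occurs infinitely often.

\begin{defi}\label{defi:spaces}
To define $\bX$, start with the stack that has one edge, of length $1$, with footprint $[0,1]$. At its upper vertex attach, for each $j\geq1$, a rescaled copy of $X_j$ with base $[4^{-j},2\cdot4^{-j}]$.

To define $\bY$, start instead with the footprint $[0,\infty)$. Rescale $X_j$ so that its shortest edges have length $j$, and attach these stacks along consecutive intervals, starting at $0$.

In both cases we call the initial stack the \emph{floor} and the attached stacks the \emph{towers}.
\end{defi}

\section{Geometric properties of the spaces}\label{sec:geometry}

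We begin with curvature.

\begin{lemm}\label{lemm:cat}
For every stack $X$, we have $d\le d_1\le\sqrt2\,d$, and $(X,d)$ is $\CAT(0)$.
\end{lemm}

\begin{proof}
The $\ell^2$-product metric is at least $d_1/\sqrt2$ and at most $d$, which gives the second inequality. For the first, let $(x,p),(x',p')\in X$, and let $p\wedge p'$ be the last common point of the geodesics from $o$ to $p$ and to $p'$. Descend from $(x,p)$ to $(x,p\wedge p')$, move straight to $(x',p\wedge p')$, and ascend to $(x',p')$. Since the footprints are nested and convex, this path lies in $X$. Its length is the $d_1$-distance between its endpoints.

Enumerate the non-root vertices so that parents precede their children. Let $Z_i$ be the union of the first $i$ sets $Q_v\times e_v$. The nearest point projection of $\T$ onto the union of the first $i$ edges induces a retraction $X\to Z_i$ that does not increase lengths. Hence the length metric of $Z_i$ is the restriction of $d$. The space $Z_{i+1}$ is obtained by gluing a convex Euclidean set $Q_v\times e_v$ to $Z_i$ along $Q_v\times\{w\}$, where $w$ is the parent of $v$. On this set $d$ is the Euclidean metric, so it is complete and convex in both spaces. By Theorem \ref{thm:gluing}, each $Z_i$ is $\CAT(0)$, and therefore so is $X$.
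\end{proof}

For the rest of this section, stacks carry the metric $d_1$. We estimate covering numbers first in the trees, then in the finite stacks, and finally in $\bX$ and $\bY$.

\begin{lemm}\label{lemm:treecover}
If $A\subset T_k$, $\diam A\le R$ and $0<r\le R$, then
\[
\mathcal N(A,r)\le180\,\frac Rr\log_2\frac{8R}r .
\]
\end{lemm}

\begin{proof}
Since $T_k\subset T_{k+1}$, we may assume that $k$ is as large as we wish. For $i\le k$, the tree $T_k$ is a union of copies of $T_i$, which we call $i$-cells. They meet only at roots and tips, and at most three of them share a point. Two disjoint $i$-cells are at distance at least $h_i$. Thus a set of diameter less than $h_i$ meets at most five $i$-cells.

Let $j\ge0$ be the least integer with $h_j>r/4$. Every point of a $j$-cell is within distance $r/4$ of the spine of that cell. Indeed, this distance is $0$ if $j=0$, and at most $h_{j-1}$ otherwise. Project to the spine and cut the spine into intervals of length $r/2$. This shows that the part of $A$ in one $j$-cell can be covered by at most $6\min\{R,h_j\}/r$ sets of diameter at most $r$. If $R<h_j$, this proves the lemma.

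Otherwise, choose $i\ge j$ with $h_i\le R<h_{i+1}$. The set $A$ meets at most five $(i+1)$-cells. In each of these, the $i$-cells form a chain with one fork at its end, so $A$ meets at most $2(R/h_i+2)\le6R/h_i$ of them. The number of $j$-cells in an $i$-cell is
\[
\frac{(i+2)!}{(j+2)!}=\frac{h_i}{h_j}\cdot\frac{i+2}{j+2}\le\frac{h_i}{h_j}(1+i-j).
\]
Hence $\mathcal N(A,r)\le180(R/r)(1+i-j)$. Finally, $2^{i-j}\le h_i/h_j\le4R/r$.
\end{proof}

For $k\ge1$, the tree $\widehat T_k$ is isometric to a subtree of $T_{k+1}$. The estimate of Lemma \ref{lemm:treecover} is scale invariant, so it holds in every rescaled copy of $\widehat T_k$. It also holds in every segment.

\begin{lemm}\label{lemm:stackcover}
There is an absolute constant $C$ with the following property. Let $\Lambda\ge2$, and suppose that $L>\Lambda\ell$. If $A\subset X(k,\bN)$ and $\diam A\le\Lambda r$, then $\mathcal N(A,r)\le C\Lambda^2\log\Lambda$.
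\end{lemm}

\begin{proof}
If $r>\ell=16H$, then the retraction $(x,p)\mapsto(x,o)$ onto a segment moves points by less than $r/8$, and the claim follows. Otherwise let $n\le L$ be the largest integer with $r\le\ell r_n$. Let $\pi$ be the retraction onto the rectangles of level at most $n$ that is induced by the nearest point projection in $\T$. It is $1$-Lipschitz. If $n=L$, it is the identity. If $n<L$, it moves points by at most $2Hr_{n+1}<r/8$. It is therefore enough to cover $\pi(A)$ by sets of diameter at most $r/2$.

All footprints of level at most $n$ have their endpoints in $\ell r_n\Z$. Let $I\subset[0,L]$ be a closed interval between consecutive points of this grid, and let $\T_I$ be the union of the edges of level at most $n$ whose footprint contains $I$. Then $\pi(A)$ is contained in the union of the sets $I\times\T_I$. By Sections \ref{sec:block} and \ref{sec:iteration}, the tree $\T_I$ is built as follows. Its edges of level $0$ form a copy of $\widehat T_k$. At each of its vertices of level $j<n$, exactly one copy of $r_{j+1}\widehat T_k$ is attached.

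We claim that a subset of $\T_I$ of diameter at most $\Lambda r$ is contained in at most three edges and one copy of $r_n\widehat T_k$, or else in at most four edges. This is clear if $n=0$. If $n\ge1$, the convex hull of the subset has diameter at most $\Lambda\ell r_n<r_{n-1}$. So it contains at most one vertex that is the root or has level less than $n$. Such a vertex is incident to at most three edges of its own copy of $G$, and it carries at most one attached copy in $\T_I$. The claim follows. By Lemma \ref{lemm:treecover}, the subset can be covered by $O(\Lambda\log\Lambda)$ sets of diameter at most $r/4$.

Now cover the projection of $A$ to $\R$ by at most $5\Lambda$ intervals of length $r/4$. Each of these meets at most two of the intervals $I$, because $r\le\ell r_n$. For each such $I$, apply the previous paragraph to the projection of $\pi(A)\cap(I\times\T_I)$ to $\T_I$. Taking products gives the required cover.
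\end{proof}

\begin{prop}\label{prop:dimension}
The spaces $\bX$ and $\bY$ have Assouad dimension $2$.
\end{prop}

\begin{proof}
Both spaces contain a rectangle, so only the upper bound needs proof. Let $s>2$, and choose $\Lambda\ge2$ with $C\Lambda^2\log\Lambda\le\Lambda^s$. Iterating Lemma \ref{lemm:stackcover} shows that $X(k,\bN)$ is $(\Lambda^s,s)$-homogeneous whenever $L>\Lambda\ell$. Since $L/\ell=m^mN_0\cdots N_{m-1}$, this excludes only finitely many pairs $(k,\bN)$. Each excluded stack is a finite union of rectangles. Hence there is a constant $C_s$ such that all towers are $(C_s,s)$-homogeneous.

Let $A$ be a subset of $\bX$ or $\bY$ with $\diam A\le R$, and let $0<r\le R$. A tower whose base has length $b$ has height at most $b$ and diameter at most $3b$. The towers with $b\le r/8$ can be retracted to the floor by moving points at most $r/8$. So the part of $A$ in these towers and in the floor is covered by $O((R/r)^2)$ sets of diameter at most $r$.

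If $b>r/8$, then the part of $A$ in the tower is covered by $C_s'(\min\{R,b\}/r)^s$ such sets, where $C'_s$ depends only on $s$. The bases of the towers that meet $A$ do not overlap, and they all meet an interval of length $R$. Therefore $\sum\min\{R,b\}\le3R$, and these towers require at most $C_s'(3R/r)^s$ sets in total.
\end{proof}

\section{Non-embeddability}\label{sec:nonembedding}

In this section $E$ is a uniformly convex Banach space. We first show that the trees $T_k$ cannot be embedded online with bounded distortion.

\begin{defi}\label{defi:online}
An \emph{online embedding} of $T_k$ in $E$ with distortion $D\geq1$ is a map $\varphi$ from the admissible histories to $E$ such that
\begin{equation}\label{equ:online}
D^{-1}d_\sigma(i,j)\le\|\varphi(\sigma|i)-\varphi(\sigma|j)\|\le d_\sigma(i,j)
\end{equation}
for every complete history $\sigma$ and all $0\le i,j\le m$.
\end{defi}

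Thus $\varphi(\sigma|i)$ is the position given to the vertex $i$, and it may depend only on what has been revealed up to time $i$.

\begin{lemm}\label{lemm:online}
If $T_k$ has an online embedding in $E$ with distortion $D$, then
\[
\prod_{j=1}^k\Big(1-\frac{2\delta_E(1/D)}{j+1}\Big)\ge\frac1D .
\]
\end{lemm}

\begin{proof}
Write $\delta=\delta_E(1/D)$, and extend $\varphi$ by zero to the histories that are not admissible. We build a history one vertex at a time. For a vertex $z$, let $\bar z\in E$ be the value of $\varphi$ on the history that ends with the creation of $z$. For the vertex $0$, this is the empty history.

We define procedures $P_j(u)$, each of which adds vertices above an existing vertex $u$ and returns one of them. The procedure $P_0(u)$ adds a child of $u$ and returns it. For $j\ge1$, the procedure $P_j(u)$ sets $u_0=u$ and makes the following $j+2$ calls, in this order:
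\[
u_i=P_{j-1}(u_{i-1})\quad(i=1,\dots,j),\qquad w=P_{j-1}(u_j),\qquad w'=P_{j-1}(u_j).
\]
It returns $w$ if $\|\bar w-\bar u_{j-1}\|\le\|\bar w'-\bar u_{j-1}\|$, and $w'$ otherwise.

By induction, whatever the values of $\varphi$ are, the vertices added by $P_j(u)$ form together with $u$ a copy of $T_j$, with root $u$ and with the returned vertex as its tip. Hence $P_k(0)$, started from the empty history, produces a complete history $\sigma$. We may apply \eqref{equ:online} to $\sigma$.

Let $R_0=1$ and $R_j=(j+1-2\delta)R_{j-1}$, so that $0<R_j\le h_j$. We claim that whenever a call $P_j(u)$ in this run returns $z$, we have
\begin{equation}\label{equ:tip}
\|\bar z-\bar u\|\le R_j .
\end{equation}
For $j=0$ this follows from \eqref{equ:online}. Let $j\ge1$ and write $R=R_{j-1}$. By induction, the vectors
\[
a=\bar u_j-\bar u_{j-1},\qquad b=\bar w-\bar u_j,\qquad b'=\bar w'-\bar u_j
\]
have norm at most $R$. Since $d_\sigma(w,w')=2h_{j-1}$, we have $\|b-b'\|\ge2h_{j-1}/D\ge2R/D$. So one of $\|a-b\|$ and $\|a-b'\|$ is at least $R/D$. By the definition of $\delta$,
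\[
\|\bar z-\bar u_{j-1}\|=\min\{\|a+b\|,\|a+b'\|\}\le2(1-\delta)R .
\]
Also $\|\bar u_{j-1}-\bar u\|\le(j-1)R$ by induction, and \eqref{equ:tip} follows.

For the call $P_k(0)$, the inequalities \eqref{equ:online} and \eqref{equ:tip} give $h_k/D\le R_k$. This is the stated inequality.
\end{proof}

The product in Lemma \ref{lemm:online} tends to $0$ as $k\to\infty$. The next proposition is the main step. It derives an online embedding from an ordinary embedding of the stack.

\begin{prop}\label{prop:main}
For every $D\ge1$ there are $k$ and $\bN$ such that no map $F$ from the nodes of $X(k,\bN)$ to $E$ satisfies
\begin{equation}\label{equ:bilip}
D^{-1}d_1(p,p')\le\|F(p)-F(p')\|\le d_1(p,p')
\end{equation}
for all nodes $p,p'$.
\end{prop}

\begin{proof}
By Lemma \ref{lemm:online}, we can fix $k\geq1$ so that $T_k$ has no online embedding in $E$ with distortion $3D$. This determines $m$, $H$ and $\ell_m$. Put $\epsilon=1/(4D)$. A window in an interval of generation $i$ has length $b_i=m\ell_{i+1}$, which depends only on $k$ and on $N_{i+1},\dots,N_{m-1}$. We can therefore choose $N_{m-1},\dots,N_0$, in this order, so that
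\begin{equation}\label{equ:choice}
\frac{3HD}{N_i}<\delta_E(\epsilon/b_i)\qquad(0\le i<m).
\end{equation}

Suppose that $F$ satisfies \eqref{equ:bilip}. For $0\le n\le L$, let $S_n$ be the maximum of
\[
\frac{\|F(x+r_n,v)-F(x,v)\|}{r_n}
\]
over all tiles $[x,x+r_n]\times\{v\}$ of level $n$. Then $1/D\le S_n\le1$. We claim that
\begin{equation}\label{equ:increase}
S_{n+1}\ge S_n+1/L\qquad(0\le n<L).
\end{equation}
This gives $S_L\ge S_0+1>1$, which is the desired contradiction.

Suppose that \eqref{equ:increase} fails for some $n$, and write $S=S_{n+1}$. Consider the copy of $G$ attached along a tile that realizes $S_n$. Rescale both this copy and the values of $F$ by $1/r_{n+1}$, and identify the copy with $G$. Then $F$ is defined at all points $(x,v)\in G$ for which $x$ is an integer and $v$ is a vertex, and \eqref{equ:bilip} still holds. Moreover,
\begin{equation}\label{equ:base}
\|F(L,o)-F(0,o)\|=S_nL>SL-1 .
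\end{equation}
By the definition of $S$, for every labelled interval $J$ and all integers $x<y$ in $J$,
\begin{equation}\label{equ:lines}
\|F(y,v_J)-F(x,v_J)\|\le S(y-x).
\end{equation}
Let $\theta$ be the unit vector in the direction of $F(L,o)-F(0,o)$, and let $\theta^*$ be a functional of norm $1$ with $\theta^*(\theta)=1$. Define
\[
g_J(x)=F(x,v_J)-Sx\,\theta\qquad(x\in J\cap\Z).
\]

\smallskip
\emph{Step 1. Each interval $J$ of generation $i<m$ has a window $W$ such that}
\begin{equation}\label{equ:frozen}
\|g_J(y)-g_J(x)\|\le\epsilon\qquad\text{for all }x,y\in W\cap\Z .
\end{equation}

For a subinterval $[x,y]$ of $J$ with integer endpoints, define the defect
\[
\Delta_J([x,y])=S(y-x)-\theta^*\big(F(y,v_J)-F(x,v_J)\big).
\]
It is additive in the interval, and it is nonnegative by \eqref{equ:lines}. Let $J_0=[0,L]$. The vertex $v_{J_0}$ is at distance $1$ from $o$, so \eqref{equ:bilip} and \eqref{equ:base} give $\Delta_{J_0}(J_0)\le3$. The vertex $v_J$ is at distance at most $h_k$ from $v_{J_0}$. Comparing the values of $F$ over the two endpoints of $J$, we obtain
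\[
\Delta_J(J)\le\Delta_{J_0}(J)+2h_k\le3+2h_k\le3H .
\]
Hence one of the $N_i$ windows $W$ of $J$ satisfies $\Delta_J(W)\le3H/N_i$.

Let $x<y$ be integers in $W$, and put
\[
a=\frac{F(y,v_J)-F(x,v_J)}{S(y-x)} .
\]
Then $\|a\|\le1$ by \eqref{equ:lines}. Since $S(y-x)\ge1/D$, we also have $\theta^*(a)\ge1-3HD/N_i$. By \eqref{equ:choice},
\[
\tfrac12\|a+\theta\|\ge\tfrac12\big(\theta^*(a)+1\big)>1-\delta_E(\epsilon/b_i).
\]
Therefore $\|a-\theta\|<\epsilon/b_i$. As $g_J(y)-g_J(x)=S(y-x)(a-\theta)$ and $S(y-x)\le b_i$, this proves \eqref{equ:frozen}.

\smallskip
\emph{Step 2. The tree $T_k$ has an online embedding with distortion $3D$.}

To each admissible history $\sigma$ we assign an interval $J_\sigma$ with label $\sigma$, together with a subinterval $W_\sigma\subset J_\sigma$. The empty history is assigned $J_0$. If $\sigma$ has length less than $m$, let $W_\sigma$ be a window of $J_\sigma$ that satisfies \eqref{equ:frozen}. For each admissible extension $\sigma'$ of $\sigma$ by one term, let $J_{\sigma'}$ be an interval with label $\sigma'$ inside $W_\sigma$. Such an interval exists because every extension occurs in every window. If $\sigma$ is complete, let $W_\sigma=J_\sigma$. Finally, let $x_\sigma$ be the left endpoint of $W_\sigma$, and put
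\[
\psi(\sigma)=g_{J_\sigma}(x_\sigma).
\]

Let $\sigma$ be complete, and write $x=x_\sigma$ and $v_i=v_{J_{\sigma|i}}$. The point $x$ lies in all the intervals $W_{\sigma|i}$. By \eqref{equ:frozen},
\[
\big\|\psi(\sigma|i)-\big(F(x,v_i)-Sx\,\theta\big)\big\|\le\epsilon\qquad(0\le i\le m).
\]
By Section \ref{sec:block}, $d_1((x,v_i),(x,v_j))=d_\sigma(i,j)$. Thus \eqref{equ:bilip} gives
\[
D^{-1}d_\sigma(i,j)-2\epsilon\le\|\psi(\sigma|i)-\psi(\sigma|j)\|\le d_\sigma(i,j)+2\epsilon .
\]
For $i\ne j$ we have $2\epsilon\le d_\sigma(i,j)/(2D)$. So the middle term lies between $d_\sigma(i,j)/(2D)$ and $\frac32d_\sigma(i,j)$, and $\frac23\psi$ is an online embedding with distortion $3D$.

This contradicts the choice of $k$ and proves \eqref{equ:increase}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The floor and the towers of $\bX$ are compact, and the towers converge to a point of the floor. Hence $\bX$ is compact. It is $\CAT(0)$ by Lemma \ref{lemm:cat}, and it has Assouad dimension $2$ by Proposition \ref{prop:dimension}. A bi-Lipschitz embedding of $\bX$ in $E$ has some finite distortion $D$ with respect to $d_1$. Restricting it to the towers, we obtain a map satisfying \eqref{equ:bilip} for every $k$ and $\bN$. This contradicts Proposition \ref{prop:main}.

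It remains to find the $\CAT(-1)$ metric. Let $z$ denote arc length on $e_v$, let $c_v$ be the midpoint of $Q_v$, and give the rectangle $Q_v\times e_v$ the line element
\[
ds^2=dx^2+\cosh^2(x-c_v)\,dz^2 .
\]
These are Fermi coordinates on the hyperbolic plane. The rectangle becomes the intersection of a tubular neighborhood of the geodesic $\{x=c_v\}$ with the strip between two geodesics perpendicular to it, so it is convex. Its top and bottom sides are geodesics parametrized at unit speed by $x$. Gluing the rectangles in the order used in Lemma \ref{lemm:cat}, we obtain from Theorem \ref{thm:gluing} a $\CAT(-1)$ metric $d'$ on $\bX$. Since $|x-c_v|\le1/2$, we have $d\le d'\le\cosh(1/2)\,d$.
\end{proof}

\section{Square complexes and solids}\label{sec:models}

\begin{proof}[Proof of Theorem \ref{thm:square}]
All edge lengths and all finite endpoints of footprints in $\bY$ are integers. Cutting into unit squares therefore makes $\bY$ a square complex, and $d$ is its usual piecewise Euclidean metric. It is locally finite because a bounded set meets only finitely many towers. It is $\CAT(0)$ and doubling by Lemma \ref{lemm:cat} and Proposition \ref{prop:dimension}.

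Suppose that $\bY$ embeds quasi-isometrically in a superreflexive space $E$. We may assume that $E$ is uniformly convex. Distinct nodes of the $j$th tower are at $d_1$-distance at least $j$. So there is a $D$ such that, for all large $j$, the embedding has distortion at most $D$ on these nodes. Every $X(k,\bN)$ occurs for arbitrarily large $j$, which contradicts Proposition \ref{prop:main}.

Conversely, suppose that $E$ is not superreflexive. Write $E\cong\R\oplus E_0$, where $E_0$ is a closed hyperplane. Then $E_0$ is not superreflexive either. Every finite subset of a metric tree embeds with distortion at most $2$ in a rescaled complete binary tree. By Theorem \ref{thm:bourgain}, the finite subsets of $\R\times\T$ thus embed in $E$ with uniformly bounded distortion. By Theorem \ref{thm:ostrovskii}, the vertex set of the square complex has a bi-Lipschitz embedding in $E$. Composing with a nearest vertex map gives a quasi-isometric embedding of $\bY$.
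\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solid}]
Let $\T$ and $Q_v$ be the tree and the footprints of $\bX$. Choose nondegenerate compact intervals $I_v$ such that the interval of a child is contained in that of its parent, and siblings have disjoint intervals. For the floor, take $I_v=[0,1]$. For the lowest non-root vertex of the $j$th tower, take $I_v\subset[4^{-j},2\cdot4^{-j}]$, with length at most that of the shortest edge of this tower. Let $K_0$ be the stack over $\R^2$ with footprints $Q_v\times I_v$. It is compact, and it is $\CAT(0)$ by Lemma \ref{lemm:cat}.

The map $((x,y),p)\mapsto((x,p),y)$ is a bi-Lipschitz embedding of $K_0$ in $\bX\times\R$. Hence $K_0$ is doubling. Next fix a tower. Choose $y_v\in I_v$ for each of its non-root vertices, and give its root the same value as the root's child. For distinct vertices $v,w$ of the tower, $|y_v-y_w|\le d_\T(v,w)$. So $(x,v)\mapsto((x,y_v),v)$ embeds the nodes of the tower in $K_0$, and it changes $d_1$ by a factor of at most $2$. By Proposition \ref{prop:main}, $K_0$ does not embed in any uniformly convex space.

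Define $\iota:K_0\to\R^3$ by $\iota((x,y),p)=(x,y,d_\T(o,p))$, and let $K=\iota(K_0)$. Since siblings have disjoint footprints, $\iota$ is injective, and so it is a homeomorphism onto $K$. It clearly does not increase the lengths of paths. It does not decrease them either. Indeed, a path from $(\xi,p)$ to $(\xi',p')$ passes through a point whose tree coordinate is $p\wedge p'$. For the two resulting pairs of points, the $\ell^2$-product distance equals the Euclidean distance between the images. Inserting such points into any partition of the path proves the assertion. Thus $K$, with its intrinsic metric, is isometric to $(K_0,d)$.

Finally, $K$ is the union of the cube $[0,1]^3$ and the thickened towers. The $j$th tower consists of finitely many boxes, each attached to the preceding ones along its bottom face. It is therefore a polyhedral ball, and it meets the cube in a rectangle that lies in the interior of the top face of the box
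\[
U_j=\big[\tfrac34\cdot4^{-j},\tfrac94\cdot4^{-j}\big]^2\times[1-4^{-j},1].
\]
The union of $U_j$ and this tower is again a polyhedral ball. It can be mapped homeomorphically onto $U_j$ by a map that fixes the other five faces of $U_j$. These unions are pairwise disjoint, and their diameters tend to $0$. So the maps, extended by the identity, define a homeomorphism from $K$ onto the cube.
\end{proof}

We close with two questions that these examples do not settle. First, the obstruction found here applies to Hilbert space itself. We do not know whether a doubling $\CAT(0)$ space that embeds in Hilbert space must embed in some Euclidean space. Second, the space $\bX$ branches along segments, and the manifold $K$ has dimension three. We do not know whether every doubling $\CAT(0)$ disc is embeddable.

\end{document}
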